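\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gnh}{G_{n,1/2}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tw}{\widetilde{\omega}}
\DeclareMathOperator{\Var}{Var}

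\begin{document}

\title{Does the chromatic number of a random graph zigzag?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How widely is the chromatic number $\chi(\Gnh)$ of a uniformly random graph spread? The best known upper bound on the width of its distribution, due to Alon, has order $\sqrt n/\log n$. Heckel and Riordan, using a result of Heckel and Panagiotou, gave a lower bound of order $w_n=\sqrt n\log\log n/\log^3 n$, but only for an unspecified infinite set of $n$.

We determine the width for every $n$, up to a factor $n^{o(1)}$. It oscillates between $n^{1/4+o(1)}$ and $n^{1/2+o(1)}$, and this proves the Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith. We also show that the standard deviation is always $O(w_n)$, so the bound of Heckel and Riordan is best possible, as they conjectured. Finally, for $n$ in an explicit set of positive density, we find the variance asymptotically and prove that the limiting distribution is Gaussian.
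\end{abstract}

\section{Introduction}

The \emph{chromatic number} $\chi(G)$ of a graph $G$ is the least number of independent sets into which its vertices can be partitioned. If $G=\Gnh$ is chosen uniformly from the graphs on $[n]$, then $\chi(G)$ is a random variable, and we may ask both where it typically lies and how much it fluctuates. This paper concerns the second question. We begin with its history, then state our results, and then say which of the conjectures in the area remain open.

\subsection{Past results and questions}

Bollob\'as~\cite{Bol88} proved that $\chi(\Gnh)\sim n/(2\log_2n)$ with high probability (whp). We shall use the following refinement, due to Heckel. Let $c_0=2/\log2=2.8853\ldots$ and
\[
 \alpha_0=2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1,\qquad \alpha=\lfloor\alpha_0\rfloor .
\]
\begin{theorem}[\cite{Hec18}]\label{thm:location}
Whp, $\chi(\Gnh)=n/(\alpha_0-1-c_0+o(1))$.
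\end{theorem}

Shamir and Spencer~\cite{SS87} showed that the width of the distribution is $O(\sqrt n)$, and Alon improved this to $O(\sqrt n/\log n)$; see~\cite{Sco08}. Bollob\'as and Erd\H os asked for lower bounds (see~\cite{Bol04}). The first was found by Heckel~\cite{Hec21}: the width is at least $n^{1/4-o(1)}$ for infinitely many $n$. Heckel and Riordan~\cite{HR} raised the exponent to $1/2-o(1)$. They also proved the following, under a hypothesis which was verified by Heckel and Panagiotou~\cite{HP}. Set
\[
 w_n=\frac{\sqrt n\log\log n}{\log^3n}.
\]
\begin{theorem}[\cite{HR,HP}]\label{thm:HR}
There is a constant $c>0$ such that, if $\Pr(\chi(\Gnh)\in[s_n,t_n])\ge0.9$ for all $n$, then $t_n-s_n\ge cw_n$ for infinitely many $n$.
\end{theorem}

These arguments compare many different values of $n$ and show that concentration fails for one of them. They give no lower bound at a prescribed $n$.

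The width is expected to depend delicately on $n$. Let $X_s$ be the number of independent $s$-sets in $\Gnh$, let $\mu_s=\E X_s=\binom ns2^{-\binom s2}$, and define $\theta=\theta(n)$ and $\lambda=\lambda(n)$ by
\[
 \mu_\alpha=n^\theta,\qquad \lambda=\max\Bigl(\frac\theta2,\frac{1-\theta}2\Bigr).
\]
Up to $o(1)$, the exponent $\theta$ is the fractional part of $\alpha_0$, so $\lambda$ moves back and forth between $1/4$ and $1/2$. The following conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith appears in~\cite{HR}.

\begin{conjecture}[Zigzag Conjecture]\label{conj:zz}
Some sequence of intervals of length $n^{\lambda+o(1)}$ contains $\chi(\Gnh)$ whp. For fixed $\eps>0$, every sequence of intervals of length $n^{\lambda-\eps}$ contains $\chi(\Gnh)$ with probability $o(1)$.
\end{conjecture}

As evidence, Heckel and Panagiotou~\cite{HP} proved two-point concentration when the number of edges is fixed and colour classes of size above $\alpha-2$ are forbidden. For very dense random graphs, where the colour classes have bounded size, Yan~\cite{Yan} recently proved a central limit theorem.

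\subsection{Main results}

Our main result is that Conjecture~\ref{conj:zz} is true.

\begin{theorem}\label{thm:zigzag}
As $n\to\infty$ through all integers,
\[
 \Var\chi(\Gnh)=n^{2\lambda(n)+o(1)}.
\]
Moreover, for any fixed $\eps>0$ and any intervals $I_n$ of length $n^{\lambda(n)-\eps}$, we have $\Pr(\chi(\Gnh)\in I_n)\to0$.
\end{theorem}

The first half of the conjecture follows by Chebyshev's inequality. In particular, the width is at least $n^{1/4-o(1)}$ for all $n$, and it is below Alon's bound by a power of $n$ whenever $\theta$ is bounded away from $0$ and $1$.

\subsubsection*{Sharper bounds near the peaks}

Near the top of the zigzag we can remove the factor $n^{o(1)}$. The next result shows that Theorem~\ref{thm:HR} is optimal, and identifies values of $n$ at which it is attained.

\begin{theorem}\label{thm:peak}
For all $n$ we have $\Var\chi(\Gnh)=O(w_n^2)$. Along any sequence of $n$ with $\mu_\alpha=\Theta(n/\log^2n)$, intervals of length $o(w_n)$ contain $\chi(\Gnh)$ with probability $o(1)$, and so $\Var\chi(\Gnh)=\Theta(w_n^2)$.
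\end{theorem}

On the way up to each peak we obtain the limiting distribution.

\begin{theorem}\label{thm:clt}
Consider a sequence of $n$ with $n^{4/5}\le\mu_\alpha=o(n/\log^2n)$, and let
\[
 g(n)=\frac{\sqrt{\mu_\alpha}}{c_0\log^2n}\log\Bigl(\frac n{\mu_\alpha\log n}\Bigr).
\]
Then
\[
 \frac{\chi(\Gnh)-\E\chi(\Gnh)}{g(n)}+\frac{X_\alpha-\mu_\alpha}{\sqrt{\mu_\alpha}}\to0\quad\text{in mean square}.
\]
Moreover, $\Var\chi(\Gnh)\sim g(n)^2$, and the first fraction converges in distribution to $N(0,1)$.
\end{theorem}

\subsection{Conjectured behaviour}

Heckel and Riordan~\cite[\S1.3.2]{HR} make several finer conjectures. For edge probability $1/2$, Theorem~\ref{thm:peak} proves their prediction that $0<\limsup\Var\chi/w_n^2<\infty$. In its range, Theorem~\ref{thm:clt} proves their Gaussian limit, with the constant they predict. We do not prove a Gaussian limit for other $n$, nor the conjectured order $n^{1/4}/\log^{7/4}n$ at the bottom of the zigzag, and we do not treat other edge probabilities.

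\medskip
In \S\ref{s:proofs} we deduce Theorem~\ref{thm:zigzag} from two key lemmas, which are proved in \S\ref{s:key}. Theorems~\ref{thm:peak} and~\ref{thm:clt} are proved in \S\ref{s:peak}.

\section{Proofs}\label{s:proofs}

\subsection{Proof outline}

We call the two largest relevant class sizes \emph{large}. To estimate the number of $k$-colourings of $G$, we multiply the \emph{actual} number of ways to choose the large classes by the \emph{expected} number of ways to colour the remaining vertices. This gives a random variable $W_k$. We show that $\chi(G)$ is within $o(n^{1/4})$ of the point where $W_k$ passes $1$. This makes rigorous a form of the heuristic in the appendix of~\cite{HR}. We never condition on the family of large independent sets, as monotonicity gives all the comparisons that we need.

For the lower bound on the width we plant a few large independent sets, as in~\cite{Hec21,HR}. This hardly changes the law of $G$. Its effect on $W_k$, unlike its effect on $\chi$, can be estimated at a single value of $n$.

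For the upper bound we show, by an entropy argument, that the variance of $\chi$ is bounded by the logarithm of the expected number of colourings with the same class sizes as an optimal one, up to a constant factor and a small error. This logarithm is at most $n^{2\lambda+o(1)}$. The inequality is in the spirit of Chatterjee's work on extremal Gaussian fields~\cite{Cha} and of the all-or-nothing phenomenon for planted subgraphs~\cite{MNSSZ}.

To construct colourings we plant a partition and look for a second one which shares few pairs with it. This device comes from the spread lemma~\cite{ALWZ,FKNP}, in the form given by Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}. The division of the resulting sum according to the number of nearly common classes follows the second moment arguments in~\cite{Hec18,HP}; see also~\cite{Pet}.

\subsection{Preliminaries}

Throughout, $n$ is large, $G=\Gnh$, $L=\log n$ and $\mu_s(m)=\binom ms2^{-\binom s2}$. Let $a$ be the largest integer with $\mu_a\ge n^{4/5}$, and write
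\[
 A=a+1,\qquad \mu_a=n^{1+\xi}.
\]
It is standard that $\mu_s=n^{\alpha_0-s+o(1)}$ for $s=\alpha_0+O(1)$. Hence $a=\alpha_0-1-\xi+o(1)\sim c_0L$ and $2^a=\Theta(n^2/L^2)$. The ratio $\mu_s/\mu_{s+1}=(s+1)2^s/(n-s)$ is at most $n$ for $s\le a$, and equals $n^{1+o(1)}$ for $s=a+O(\sqrt L)$. It follows that $-1/5\le\xi<4/5$ and
\begin{equation}\label{eq:lambda}
 \max_{s\in\{a,A\}}\min(\mu_s,n^2/\mu_s)=n^{\max(1-|\xi|,\,\xi)+o(1)}=n^{2\lambda+o(1)}.
\end{equation}
For $a\le s\le a+2$, let $\Xi_s$ be the expected number of ordered pairs of distinct independent $s$-sets with at least two common vertices. The usual calculation (see~\cite[\S2.3]{HR}) gives
\begin{equation}\label{eq:pairs}
 \Xi_s=O(\mu_s^2L^4/n^2+\mu_sL^3/n)=o(\mu_s),\qquad \Var X_s\sim\mu_s .
\end{equation}
The same holds in $G_{m,1/2}$ for $n/2\le m\le n$, with $\mu_s(m)$ in place of $\mu_s$.

Let $\chi^*$ be the least number of colours in a colouring of $G$ with all classes of size at most $A$. Then $0\le\chi^*-\chi\le X_{a+2}$ and $\E X_{a+2}^2=o(1)$, so \emph{it suffices to prove our theorems for $\chi^*$}. Let $\bar k$ be an integer median of $\chi^*$, and let $K$ be the set of integers within $2\sqrt nL$ of $\bar k$. By Theorem~\ref{thm:location},
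\begin{equation}\label{eq:mean}
 a-n/k=c_0-\xi+o(1)\qquad\text{for }k\in K.
\end{equation}

A \emph{packing} $\pi$ is a family of disjoint non-empty subsets of $[n]$, its \emph{parts}, each of size at most $A$. We write $E(\pi)$ for the set of pairs lying inside parts, and call $\pi$ \emph{independent} if none of these pairs is an edge. The \emph{profile} of $\pi$ is $\bk=(k_s)_{s\le A}$, where $k_s$ is the number of parts of size $s$. There are $e^{O(L^2)}$ profiles. We write $|\bk|=\sum k_s$ and $\|\bk\|=\sum sk_s$, compare profiles coordinatewise, and denote unit vectors by $\be_s$.

Let $N_\bk$ be the number of independent packings with profile $\bk$, and let $R_\bk=N_\bk/\E N_\bk$. With $d_s=s!2^{\binom s2}$, we have
\begin{equation}\label{eq:F}
 \E N_\bk=\binom n{\|\bk\|}F(\bk),\quad\text{where}\quad F(\bk)=\frac{\|\bk\|!}{\prod_sk_s!\,d_s^{k_s}},\qquad
 \frac{F(\bk)}{F(\bk-\be_s)}=\frac{\mu_s(\|\bk\|)}{k_s}.
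\end{equation}
If $\pi$ is a fixed packing with profile $\bk$, then by symmetry every isomorphism-invariant function $f$ satisfies
\begin{equation}\label{eq:bias}
 \E[R_\bk f(G)]=\E f(G-E(\pi)).
\end{equation}

\begin{lemma}\label{lem:good}
Let $\cG$ be the event that $|\chi^*-\bar k|\le\sqrt nL$ and that $R_\bk\le e^{L^3}R_\bj$ for all profiles $\bj\le\bk$. Then $\Pr(\cG)\ge1-e^{-\Omega(L^2)}$.
\end{lemma}
\begin{proof}
The first condition follows from Azuma's inequality and vertex exposure, as in~\cite{SS87}. For the second, take packings $\pi_0\subseteq\pi$ with profiles $\bj$ and $\bk$, and read $0/0$ as $0$. Deleting edges cannot decrease $R_\bj$, so by \eqref{eq:bias},
\[
 \E\frac{R_\bk}{R_\bj}=\E\frac1{R_\bj(G-E(\pi))}\le\E\frac1{R_\bj(G-E(\pi_0))}=\Pr(R_\bj>0)\le1.
\]
Now apply Markov's inequality and a union bound.
\end{proof}

A profile $\bk$ is \emph{complete} if $\|\bk\|=n$. We then write $\bk=\bt+\br$, where the \emph{large part} $\bt$ consists of the entries $k_a,k_A$ and the \emph{small part} $\br$ of the others. Define
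\begin{equation}\label{eq:W}
 W(\bk)=N_\bt F(\br)=R_\bt F(\bk),\qquad W_k=\max\{W(\bk):\bk\text{ complete},\ |\bk|=k\}.
\end{equation}
Adding edges to $G$ cannot increase $W_k$.

Call $\bk$ \emph{feasible} if $\E N_{k_s\be_s}\ge e^{-L^3}$ for $s=a,A$. Since $\log\E N_{t\be_s}$ is concave in $t$ and vanishes at $0$, decreasing $k_a$ or $k_A$ preserves feasibility. Since $\E N_{t\be_s}\le(e\mu_s/t)^t$, a feasible profile has
\begin{equation}\label{eq:feas}
 k_s\le e^2\mu_s+L^3\qquad(s=a,A).
\end{equation}
On $\cG$, every profile with $N_\bt\ge1$ is feasible, as we see by taking $\bj=\mathbf 0$ in Lemma~\ref{lem:good}.

\subsection{The entropy lemma}

\begin{lemma}\label{lem:entropy}
Let $M$ be a random independent packing of $G$, with random profile $\bk$. Suppose that, given $G$ and $\bk$, it is uniform among the $N_\bk$ possibilities. Let $\Lambda>0$, and let $f$ and $\zeta_b\ge0$ be functions of $G$ such that
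\[
 |f(G+b)-f(G)|\le\Lambda\,\Pr(b\in E(M)\mid G)+\zeta_b(G)
\]
whenever the pair $b$ is not an edge of $G$. Then
\[
 \Var f\le4\Lambda^2\bigl(\E\log(1/R_\bk)+O(L^2)\bigr)+2\sum_b\E\zeta_b^2 .
\]
\end{lemma}
\begin{proof}
List the pairs as $b_1,b_2,\dots$. Let $x_i$ indicate that $b_i$ is an edge, let $\cF_i=\sigma(x_1,\dots,x_i)$, and put $h_i=\Pr(b_i\in E(M)\mid\cF_{i-1})$. Note that $b_i\in E(M)$ implies $x_i=0$, so $h_i\le1/2$. The $i$th martingale difference of $f$ has absolute value
\[
 \bigl|\E[(f(G+b_i)-f(G))(1-x_i)\mid\cF_{i-1}]\bigr|\le\Lambda h_i+\E[\zeta_{b_i}\mid\cF_{i-1}].
\]
Hence $\Var f\le2\Lambda^2\sum_i\E h_i^2+2\sum_b\E\zeta_b^2$.

Given $\cF_{i-1}$ and $b_i\notin E(M)$, the probability that $x_i=1$ is $\frac12+\frac{h_i}{2(1-h_i)}$. A coin with bias $\frac12+\delta$ has entropy at most $\log2-2\delta^2$. So, writing $H$ for entropy,
\[
 H(x_i\mid\cF_{i-1},M)\le\E\bigl[(1-h_i)\log2-h_i^2/2\bigr].
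\]
By the chain rule, the mutual information of $M$ and $G$ satisfies
\[
 I(M;G)\ge(\log 2)\,\E|E(M)|+\tfrac12\sum_i\E h_i^2 .
\]
On the other hand, if $P_\bk$ is the number of all packings with profile $\bk$, then
\[
 I(M;G)=H(M)-H(M\mid G)\le O(L^2)+\E\log P_\bk-\E\log N_\bk .
\]
As $P_\bk2^{-|E(M)|}/N_\bk=1/R_\bk$, we obtain $\sum_i\E h_i^2\le2\E\log(1/R_\bk)+O(L^2)$.
\end{proof}

\subsection{The coupling argument}

The next lemma is a restatement of the coupling in~\cite[\S2.3]{HR}.

\begin{lemma}\label{lem:coupling}
Let $s\in\{a,A\}$ and $r=o(\sqrt{\mu_s})$. Choose disjoint $s$-sets $S_1,\dots,S_r$ uniformly at random, and let $G^+$ be $G$ with the edges inside these sets deleted. If deleting edges cannot decrease $f$, then $\Pr(f(G)\le y<f(G^+))=o(1)$ for any $y=y(n)$.
\end{lemma}
\begin{proof}
Planting one random independent $s$-set in $G_{m,1/2}$ multiplies its law by $X_s/\mu_s(m)$. For $n-rs\le m\le n$ we have $\mu_s(m)\sim\mu_s$, so by \eqref{eq:pairs} this is a change of $O(\mu_s^{-1/2})$ in total variation. Apply this to the vertices outside $S_1,\dots,S_{i-1}$, for each $i\le r$. We find that $G$ and $G^+$ are at total variation distance $o(1)$. The probability in question equals $\Pr(f(G^+)>y)-\Pr(f(G)>y)$.
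\end{proof}

\subsection{Regular profiles}

Given a complete feasible profile $\bk$ with $|\bk|\in K$, maximise $F$ over the complete profiles that have $|\bk|$ parts and whose large part is at most that of $\bk$. We call a maximiser a \emph{regularisation} of $\bk$, and call any profile obtained in this way \emph{regular}. A regular profile is feasible and is a regularisation of itself. Regularising a profile which attains $W_k$, we see from \eqref{eq:W} that
\begin{equation}\label{eq:regmax}
 \text{on $\cG$, for each $k\in K$, some regular $\bk$ with $|\bk|=k$ has $W(\bk)\ge e^{-L^3}W_k$.}
\end{equation}
Optimal profiles without a constraint on the large part are analysed in~\cite{HR,HP}. We need the following variant.

\begin{lemma}\label{lem:regular}
The following hold uniformly over regular profiles $\bk=\bt+\br$, where $k=|\bk|$.
\begin{enumerate}[label=(\roman*)]
\item We have $k_A=o(k)$, and $k_{a-i}=O(k2^{-i^2/3})$ for all $i\ge0$, so all parts have size $a-O(\sqrt L)$. For fixed $i\ge1$, $k_{a-i}=\Theta(k)$.
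\item We have $k_{a-2}-k_a=\Omega(k)$ and $\|\br\|\ge0.9n$. The quantity $\rho=(n/\|\br\|)^A$ satisfies $\rho\max(1,n^{-\xi})\le n^{0.242}$.
\item Fix $\delta>0$. If $\bfm\le\bk$ has $|\bfm|\ge\delta k$ and $\sum_{s<a}(k_s-m_s)\ge\delta k$, then $F(\bfm)\le e^{-\Omega(n)}$.
\end{enumerate}
Part (i) also holds for complete profiles with $k\in K$, $k_A=0$ and $k_a\le k/100$ which maximise $F$ given $k$ and their large part.
\end{lemma}
\begin{proof}
Write $p_i=k_{a-i}$. By \eqref{eq:feas}, $p_{-1}=o(k)$. By \eqref{eq:mean}, the average of $i+1\ge0$ over the parts is less than $5$, so at least half of the parts have $i\le8$. Hence $p_{i_0}\ge k/20$ for some $0\le i_0\le8$.

For $0\le i\le j-2$, we may replace two parts of sizes $a-i$ and $a-j$ by parts of sizes $a-i-1$ and $a-j+1$. This does not increase the large part, so it does not increase $F$. As $d_s/d_{s-1}=s2^{s-1}$, we get
\begin{equation}\label{eq:exchange}
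 2^{j-i-1}p_ip_j\le(p_{i+1}+2)(p_{j-1}+2).
\end{equation}
With $i=i_0$ this gives $p_j=O(2^{-j}(p_{j-1}+2))$. Since the $p_j$ are integers, $p_j=O(2^{-j}p_{j-1})$ for $j$ above some constant. This proves the tail bound.

It suffices to prove the other statements along a subsequence on which $\xi$ converges and $p_i/k\to\kappa_i$ for each $i$. In the rest of this proof $\xi$ denotes the limit. The tail bound shows that $(\kappa_i)_{i\ge0}$ is a probability distribution with mean $c_0-\xi\in[2.085,3.086]$. By \eqref{eq:exchange}, $2\kappa_{i-1}\kappa_{i+1}\le\kappa_i^2$ for $i\ge1$. For $i\ge2$ the reverse replacement is also allowed, so equality holds. Some $\kappa_i$ with $i\ge3$ is positive, because the mean exceeds $2$. Therefore there are $c,y>0$ with
\[
 \kappa_i=c\,y^i2^{-\binom i2}\quad(i\ge1),\qquad \kappa_0\le c .
\]
This proves (i). For the last sentence of the lemma, note that there $i_0\ge1$, so the proof of (i) uses only replacements among small parts.

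Let $S(y)=\sum_{i\ge0}y^i2^{-\binom i2}$ and $\phi(y)=yS'(y)/S(y)$. Both functions are increasing, and $\phi(y)=(1-1/S(y))(1+\phi(y/2))$. Summing the series gives
\[
 \phi(1)<1,\quad\phi(2)<1.7,\quad\phi(2.9)<2.084,\quad\phi(4)>2.5,\quad S(2.9)>12.47.
\]
Let $B_j=\sum_{i\ge j}\kappa_i$ and $\iota_j=B_j^{-1}\sum_{i\ge j}i\kappa_i$. Then $\iota_j=j+\phi(y2^{-j})$ for $j\ge1$, and the mean is $\iota_0=B_1(1+\phi(y/2))$. As $\iota_0>2$, we have $y>2$, and so $\kappa_2>2\kappa_0$. Also $\kappa_0S(y)\le1$. If $\kappa_0\ge1/S(2.9)$, then $y\le2.9$ and hence $\iota_0\le\phi(2.9)$, which is false. Thus $B_1>11.47/12.47>0.91$, and $c_0\log(1/B_1)<0.2415$. Now $\iota_0\le3.086$ forces $y<8$.

By Stirling's formula and feasibility,
\begin{equation}\label{eq:top}
 0\le\lim n^{-1}\log\E N_{k_a\be_a}=-B_1\log B_1-\kappa_0+\xi\kappa_0/c_0 .
\end{equation}
Since $-B_1\log B_1\le\kappa_0$, this forces $\kappa_0=0$ when $\xi<0$. As $\rho=n^{c_0\log(1/B_1)+o(1)}$, part (ii) follows.

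For (iii), we may also assume that $m_{a-i}/k\to\tau_i\le\kappa_i$. Put $\tau=\sum\tau_i$. We have $n^s/d_s\le2n^{1+\xi+i+o(1)}$ for $s=a-i$, and $\sum\log m_s!\ge|\bfm|L-o(n)$. Since $kL\sim n/c_0$, Stirling's formula gives
\[
 \limsup n^{-1}\log F(\bfm)\le\Psi:=\tau\log\tau-\tau+c_0^{-1}\sum_i\tau_i(\xi+i).
\]
For given $\tau$, the unique maximiser of $\Psi$ fills the largest indices first. The maximum is a strictly convex function of $\tau$ on each interval $[B_{j+1},B_j]$, and its value at $B_j$ is $-B_j\Gamma_j$, where
\[
 \Gamma_j=1-\log B_j-(\xi+\iota_j)/c_0 .
\]
Here $\Gamma_0=0$, and $B_1\Gamma_1$ is the right-hand side of \eqref{eq:top}, so $\Gamma_1\ge0$. For $j\ge1$ and $h=\kappa_j/B_j$,
\[
 \Gamma_{j+1}-\Gamma_j=-\log(1-h)-h(\iota_{j+1}-j)/c_0\ge h\bigl(1-(1+\phi(2))/c_0\bigr)>0.
\]
So $\Gamma_j>0$ for $j\ge2$. Hence $\Psi<0$ unless $\tau=0$ or $\tau_i=\kappa_i$ for all $i\ge1$. The hypotheses of (iii) exclude both cases.
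\end{proof}

For $s\in\{a,A\}$, adding $\bv_s=\be_s+\be_{2a-2-s}-2\be_{a-1}$ to a complete profile $\bk$ creates a large part and preserves $|\bk|=k$ and $\|\bk\|=n$. Suppose that $k_{a-1},k_{a-2},k_{a-3}=\Theta(k)$, and let $\br^+$ be the new small part. Since $d_sd_{2a-2-s}=\Theta(d_{a-1}^2)$,
\begin{equation}\label{eq:move}
 \frac{F(\bk+\bv_s)}{F(\bk)}=\Theta\Bigl(\frac k{k_s+1}\Bigr),\qquad
 \frac{F(\br^+)}{F(\br)}=\Theta\Bigl(\frac k{\mu_s(\|\br\|)}\Bigr).
\end{equation}
If $\bk$ is regular and $\bj\le\bt$, let $\br_\bj$ be the small part of $\bk-j_a\bv_a-j_A\bv_A$. Then $(\bt-\bj)+\br_\bj$ is a complete profile with $k$ parts. By Lemma~\ref{lem:regular}, \eqref{eq:move} applies at each step, so for a constant $C$,
\begin{equation}\label{eq:convert}
 F(\br)\le F(\br_\bj)\prod_{s=a,A}(Ck\rho/\mu_s)^{j_s}.
\end{equation}

\begin{lemma}\label{lem:slope}
On $\cG$, for all $k,k'\in K$ we have
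\[
 \log W_{k'}-\log W_k=(c_0+o(1))L^2(k'-k)+O(L^3).
\]
\end{lemma}
\begin{proof}
Take $\bk$ as in \eqref{eq:regmax} and add $k'-k$ times the vector $(a-1)\be_{a-2}-(a-2)\be_{a-1}$. The result is complete, has $k'$ parts and has the same large part. The two entries involved remain $\Theta(k)$. So each copy of the vector multiplies $F$ by $e^{O(a)}d_{a-1}^{a-2}/d_{a-2}^{a-1}=2^{a^2/2+O(a)}=e^{(c_0+o(1))L^2}$. This proves the lower bound, for either sign of $k'-k$. Exchanging $k$ and $k'$ gives the upper bound.
\end{proof}

\subsection{The key lemmas}

We now state the two lemmas proved in \S\ref{s:key}. The first says that colourings exist soon after $W_k$ becomes large.

\begin{lemma}\label{lem:exist}
Let $D=\lceil n^{0.246}\rceil$ and $k\in K$. The probability that $\cG$ holds, $W_k\ge e^D$ and $\chi^*>k+D$ is at most $e^{-L^2}$.
\end{lemma}

\begin{corollary}\label{cor:structure}
With probability $1-e^{-\Omega(L^2)}$, for all $k\in K$ we have
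\[
 \log W_k=(c_0+o(1))L^2(k-\chi^*)+O(n^{0.247}),
\]
with deterministic bounds on the error terms.
\end{corollary}
\begin{proof}
If $\bk$ is the profile of an optimal colouring, then on $\cG$ we have $W(\bk)\ge e^{-L^3}R_\bk F(\bk)=e^{-L^3}N_\bk$. So $\log W_{\chi^*}\ge-L^3$. By Lemma~\ref{lem:exist} and a union bound over $K$, we may also assume that $\log W_{\chi^*-D-1}<D$. Now apply Lemma~\ref{lem:slope}.
\end{proof}

The second lemma bounds the error in the ordinary first moment. Let
\[
 Q(\bk)=\sqrt n+\sum_{s=a,A}\min(k_s,k_s^2/\mu_s).
\]
\begin{lemma}\label{lem:first}
Uniformly over complete feasible $\bk$ with $|\bk|\in K$, we have $\log F(\bk)\le n^{o(1)}Q(\bk)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:zigzag}}

For the upper bound, let $\bk$ be the profile of a colouring attaining $\chi^*$, chosen by a fixed rule, and let $M$ be a uniformly random colouring with this profile. Adding an edge $b$ increases $\chi^*$ by at most $1$, and leaves it unchanged unless $b\in E(M)$ for every choice of $M$. So Lemma~\ref{lem:entropy} applies with $\Lambda=1$ and $\zeta_b=0$, and gives
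\[
 \Var\chi^*\le4\E\log F(\bk)+O(L^2).
\]
On $\cG$ the profile $\bk$ is feasible, so $\log F(\bk)\le n^{2\lambda+o(1)}$ by Lemma~\ref{lem:first}, \eqref{eq:feas} and \eqref{eq:lambda}. Off $\cG$ we use $\log F(\bk)\le nL$. Hence $\Var\chi^*\le n^{2\lambda+o(1)}$.

We turn to the statement about intervals, which also gives the lower bound on the variance by Chebyshev's inequality. We may assume that $\eps<10^{-3}$ and that $I_n$ contains some $k\in K$. Let $s=a$ if $\xi\le1/2+\eps/4$, and $s=A$ otherwise. Set
\[
 T=\lfloor n^{-\eps/8}\min(\mu_s,n)\rfloor,\qquad r=\lfloor n^{-\eps/8}\sqrt{\mu_s}\rfloor,\qquad y=n^{\lambda-\eps}L^3 .
\]
Then $rs=o(T)$ and $y=o(T)$. By \eqref{eq:lambda}, $rT/\mu_s\ge n^{\lambda-\eps/2-o(1)}$, so $y=o(rT/\mu_s)$.

We claim that every complete feasible $\bk$ with $|\bk|=k$ and $k_s<T$ has $F(\bk)\le e^{-T}$. We may assume that $\bk$ is regular. Let $\bk'=\bk+T\bv_s$. Since $T=o(k)$, \eqref{eq:move} gives $F(\bk')\ge e^{2T}F(\bk)$. The profile $\bk'$ is feasible, as $\mu_s(n-2Ts)\ge2T$. Its term of index $s$ in $Q(\bk')$ is at most $4T^2/\mu_s\le4n^{-\eps/8}T$. If $s=a$, the other terms are $O(n^{0.6})$, while $T\ge n^{0.79}$. If $s=A$, they are $O(\sqrt n)$, while $T\ge n^{1/2+\eps/8-o(1)}$. In both cases Lemma~\ref{lem:first} gives $\log F(\bk')\le T$, which proves the claim.

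Let $G^+$ be as in Lemma~\ref{lem:coupling}. Whp no $S_i$ is independent in $G$, and $X_s(G^+)\le2\mu_s$. Given $G^+$, the tuple $(S_1,\dots,S_r)$ is uniform among its tuples of disjoint independent $s$-sets. Consider an independent packing $M$ of $G^+$ with at least $T$ parts of size $s$. Given all the other $S_j$, the set $S_i$ is a part of $M$ with probability at least $(T-rs)/X_s(G^+)\ge T/(4\mu_s)$. So $M$ contains no $S_i$ with probability at most $e^{-rT/(4\mu_s)}$. By Markov's inequality and a union bound over the at most $n^2$ large parts $\bt$, whp
\begin{equation}\label{eq:thin}
 N_\bt(G)\le n^3e^{-rT/(4\mu_s)}N_\bt(G^+)\le e^{-3y}N_\bt(G^+)\qquad\text{whenever }t_s\ge T.
\end{equation}

Suppose that $\chi^*\in I_n$, and that $\cG$, \eqref{eq:thin} and the conclusion of Corollary~\ref{cor:structure} hold. Then $|\log W_k(G)|\le y$. A profile $\bk$ attaining $W_k(G)$ is feasible and has $F(\bk)\ge e^{-y-L^3}$, so $k_s\ge T$ by the claim. Now \eqref{eq:thin} gives $\log W_k(G)\le y<\log W_k(G^+)$. By Lemma~\ref{lem:coupling}, this has probability $o(1)$. \qed

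\section{Proofs of the key lemmas}\label{s:key}

\subsection{Counting with weights}

Fix a packing $\pi$. Another packing $\pi'$ is independent in $G-E(\pi)$ with probability
\[
 \omega(\pi')=2^{-|E(\pi')\setminus E(\pi)|}.
\]
We also use the larger weight $\tw(\pi')=\omega(\pi')\exp(|E(\pi')\cap E(\pi)|/a^2)$. Both weights are products over the parts, and $\tw\le2\omega$ on a single part. Call a set \emph{close} if it has more than $0.95a$ vertices in one part of $\pi$.

\begin{lemma}\label{lem:weights}
The following bounds hold for the total $\tw$-weight.
\begin{enumerate}[label=(\roman*)]
\item Inside any set of $u\ge n^{0.98}$ vertices, the packings with profile $\bfm$ and no close part have weight at most $e^{O(L^2)}\binom u{\|\bfm\|}F(\bfm)$.
\item The close $s$-sets have weight at most $\nu_s:=4|\pi|A^{A-s}$.
\item For $s\in\{a,A\}$, the $s$-sets which contain a pair from $E(\pi)$, and have at most $a-1$ vertices in each part of $\pi$, have weight at most $n^{o(1)}(\mu_s/n+n^{a-s})$.
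\end{enumerate}
\end{lemma}
\begin{proof}
Put $\beta=2e^{1/a^2}$. For (i), let $\pi'$ be a uniformly random packing of the given set with profile $\bfm$. If $\pi'$ has no close part, then
\[
 \beta^{|E(\pi')\cap E(\pi)|}\le\sum_\cT\prod_{T\in\cT}\beta^{\binom{|T|}2}.
\]
Here $\cT$ runs over families of disjoint sets $T$ with $2\le|T|\le0.95a$, each inside a part of $\pi$ and inside a part of $\pi'$. Indeed, the intersections of size at least $2$ form one such family.

Generate $\pi'$ by a random permutation and use $u(u-1)\cdots(u-v+1)\ge(u/e)^v$. This shows that the sets of a given family all lie inside parts of $\pi'$ with probability at most $\prod_Te(eA/u)^{|T|-1}$. There are at most $uA^{r-1}$ choices for a set $T$ of size $r$. So the expectation of the sum is at most
\[
 \exp\Bigl(\sum_{2\le r\le0.95a}eu\Bigl(\frac{eA^2}u\Bigr)^{r-1}\beta^{\binom r2}\Bigr)
 =\exp\Bigl(e^2A^2\beta\sum_{2\le r\le0.95a}\Bigl(\frac{eA^2\beta^{(r+1)/2}}u\Bigr)^{r-2}\Bigr).
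\]
This is $e^{O(L^2)}$, since $\beta^{(r+1)/2}=O(n^{0.95})$. This proves (i).

A random $s$-subset of $[n]$ contains $v$ given vertices with probability at most $(A/n)^v$. The same expansion, over non-empty $\cT$, therefore bounds the weight of the sets in (iii) that are not close by
\[
 \mu_s\Bigl(\exp\Bigl(\sum_{2\le r\le0.95a}nA^{r-1}(A/n)^r\beta^{\binom r2}\Bigr)-1\Bigr)=O(\mu_sL^3/n).
\]
Finally, the $s$-sets meeting some part of $\pi$ in exactly $r>0.95a$ vertices have weight at most $2|\pi|A^{A-r}(n2^{-r})^{s-r}$. In this range, decreasing $r$ by one multiplies the bound by at most $n^{-0.7}$. The largest permitted value is $r=s$ in (ii) and $r=a-1$ in (iii), which gives both statements.
\end{proof}

Now let $\pi$ and $\pi'$ have the same regular profile $\bk$, with $|\bk|=k$. Let $\delta>0$ be a sufficiently small constant. Say that $\pi'$ is \emph{far} from $\pi$ if at most $\delta k$ of its small parts are close.

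\begin{lemma}\label{lem:near}
The partitions $\pi'$ with profile $\bk$ that are not far from $\pi$ have total $\omega$-weight at most $e^{O(n^{0.2})}$.
\end{lemma}
\begin{proof}
We may fix the profile $\bfm$ of the parts of $\pi'$ that are not close. Put $j=|\bfm|$ and $\bl=\bk-\bfm$.

Suppose first that $j\ge\delta k$. Choosing the close parts first, we see from Lemma~\ref{lem:weights} that the weight is at most $e^{O(L^2)}F(\bfm)\prod_s\nu_s^{\ell_s}/\ell_s!$. Apply $\nu^\ell/\ell!\le(\nu/v)^\ell e^v$ with $v=k2^{s-A}$, and note that $\sum_s(A-s)k_s=O(k)$. The product is thus at most $e^{O(k\log A)}=e^{o(n)}$. By Lemma~\ref{lem:regular}(iii), the weight is $e^{-\Omega(n)}$.

Now suppose that $j<\delta k$. Each close part $C'$ of $\pi'$ has a unique partner $C\in\pi$ with $|C\cap C'|>0.95a$, and different parts have different partners. Let $J$ be the set of the $j$ parts of $\pi$ that are not partners, and $\|J\|$ their total size. For $C\in\pi\setminus J$ put $x_C=|C\setminus C'|$ and $y_C=|C'\setminus C|$. The number of vertices outside the sets $C\cap C'$ is
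\begin{equation}\label{eq:u}
 u=\|J\|+\sum x_C=\|\bfm\|+\sum y_C .
\end{equation}
Fix $J$ and $u$. Choose all the sets $C\cap C'$, then the sets $C'\setminus C$, and then the remaining parts. The part $C'$ contributes a factor of at most $A^{x_C}(u2^{x_C-|C|})^{y_C}$. The remaining parts lie in a known set of size $u'=\max(jA,\lceil n^{0.98}\rceil)$, so by Lemma~\ref{lem:weights}(i) they contribute at most $e^{O(L^2)}\prod_s\mu_s(u')^{m_s}$.

Let $\gamma=n^{0.8}$. By \eqref{eq:u}, we may multiply each term by
\[
 1=e^{\|\bfm\|-u}\gamma^{\|\bfm\|-\|J\|}\prod_Ce^{y_C}\gamma^{y_C-x_C}.
\]
We then drop the constraints \eqref{eq:u} and sum over $x_C,y_C\ge0$ with $|C|-x_C>0.95a$. In this range $\gamma u2^{x_C-|C|}=o(1)$. Also $2^{-|C|}=n^{-2+o(1)}$ by Lemma~\ref{lem:regular}(i). So each $C$ contributes
\[
 \sum_{x,y}(A/\gamma)^x\bigl(e\gamma u2^{x-|C|}\bigr)^y\le1+2A/\gamma+un^{-1.2+o(1)},
\]
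and the product over $C$ is at most $\exp(3n^{0.2}+u)$. Summing over $u$ and over the at most $n^j$ choices of $J$, the weight is at most
\begin{equation}\label{eq:nearsum}
 e^{O(n^{0.2})}\cdot n^je^{jA}\max_J\gamma^{jA-\|J\|}\prod_s\mu_s(u')^{m_s}.
\end{equation}
This suffices if $j=0$. Otherwise let $z=\log(k/j)\in[\log(1/\delta),L]$. By Lemma~\ref{lem:regular}(i), $\sum_{C\in\pi}e^{(A-|C|)^2/5}=O(k)$. Jensen's inequality therefore shows that $jA-\|J\|$ and $jA-\|\bfm\|$ are $O(j\sqrt z)$. Moreover $u'/n\le2e^{-z/50}$ and $\mu_s(u')\le n^{1+A-s}(u'/n)^s$. So the factors after the first in \eqref{eq:nearsum} have product $\exp(O(jL\sqrt z)-\Omega(jLz))$, which is at most $1$ if $\delta$ is small enough.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:exist}}

Suppose that the lemma fails. By \eqref{eq:regmax} and the pigeonhole principle, there are a regular profile $\bk=\bt+\br$ with $k$ parts and a number $V\ge e^D$ such that the event
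\[
 \cB=\{\chi^*>k+D,\ \ W(\bk)\ge e^{-L^3}V,\ \ W_k\le eV\}
\]
has probability at least $e^{-L^3}$. Let $\cU=\{W_k\le eV\}\supseteq\cB$. This event is preserved by adding edges. So, for sets of pairs $E_1\subseteq E_2$,
\begin{equation}\label{eq:harris}
 \Pr(\cU,\ G\cap E_2=\emptyset)\le\Pr(\cU,\ G\cap E_1=\emptyset)\,2^{-|E_2\setminus E_1|}.
\end{equation}

Write each partition with profile $\bk$ as $\pi=M\cup\sigma$, where $M$ consists of the large parts. For a graph $G'$, let
\[
 Y(G')=\sum2^{-|E(\sigma)|},
\]
the sum being over all $\pi$ and all graphs $H\in\cB$ such that $M$ is independent in $H$ and $H-E(\sigma)=G'$. Since all graphs are equally likely, $\E Y=\E[1_\cB W(\bk)]\ge e^{-2L^3}V$. For each $\pi$ there are at most $2^{|E(\sigma)|}$ choices of $H$, so $Y\le N_\bk$. Consequently
\begin{equation}\label{eq:second}
 e^{-4L^3}V^2\le\E[YN_\bk]=\sum_{\pi,\pi'}2^{-|E(\sigma)|}\,\Pr(\cB,\ G\cap E_2=\emptyset),
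\end{equation}
where $\pi'$ also has profile $\bk$ and $E_2=E(M)\cup(E(\pi')\setminus E(\sigma))$.

A term vanishes unless
\begin{equation}\label{eq:overlap}
 |E(\pi')\cap E(\sigma)|>D .
\end{equation}
Indeed, otherwise at most $D$ edges of $G$ lie inside parts of $\pi'$, and then $\chi^*\le k+D$. In the remaining terms we replace $\cB$ by $\cU$. We shall use the fact that, on $\cU$,
\begin{equation}\label{eq:onU}
 \sum_{\pi:\ M\text{ independent}}2^{-|E(\sigma)|}=W(\bk)\le eV.
\end{equation}
If $\pi'$ is not far from $\pi$, apply \eqref{eq:harris} with $E_1=E(M)$, so that $2^{-|E_2\setminus E_1|}=\omega(\pi')$. By Lemma~\ref{lem:near} and \eqref{eq:onU}, these terms total at most $Ve^{O(n^{0.2})}$.

If $\pi'$ is far from $\pi$, write $\pi'=M_0\cup M_1\cup\sigma'$. Here $\sigma'$ consists of the small parts, $M_1$ of the large parts containing a pair from $E(\sigma)$, and $M_0$ of the other large parts. Apply \eqref{eq:harris} with $E_1=E(M)\cup E(M_0)$. By \eqref{eq:overlap},
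\[
 2^{-|E_2\setminus E_1|}=\omega(M_1\cup\sigma')\le e^{-D/a^2}\,\tw(M_1)\,\tw(\sigma').
\]
Fix $\pi$ and $M_0$, which determines the profile $\bj$ of $M_1$. We sum over $\sigma'$ and then over $M_1$.

Let $\bl$ be the profile of the close parts of $\sigma'$, so $|\bl|\le\delta k$. For small $\delta$, \eqref{eq:F} gives $F(\br-\bl)\le F(\br)\prod_s(k\rho n^{0.002}/\mu_s)^{\ell_s}$. By Lemma~\ref{lem:weights}(i) and (ii), for any $M_1$,
\[
 \sum_{\sigma'}\tw(\sigma')\le e^{O(L^2)}\sum_{\bl}F(\br-\bl)\prod_s\frac{\nu_s^{\ell_s}}{\ell_s!}
 \le F(\br)\exp\Bigl(O(L^2)+\rho n^{0.002}\sum_{s:\,r_s>0}\frac{k\nu_s}{\mu_s}\Bigr).
\]
The last sum is dominated by $s=a-1$ and equals $n^{-\xi+o(1)}$. By Lemma~\ref{lem:regular}(ii), the whole expression is at most $F(\br)\exp(n^{0.245})$.

A part of $M_1$ has two vertices in a part of $\sigma$. So it has at most $a-1$ vertices in each part of $\pi$, and Lemma~\ref{lem:weights}(iii) applies to it. Together with \eqref{eq:convert} and Lemma~\ref{lem:regular}(ii), this gives
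\[
 F(\br)\sum_{M_1}\tw(M_1)\le F(\br_\bj)\prod_{s=a,A}\frac{\bigl(n^{o(1)}\rho(1+n^{-\xi})\bigr)^{j_s}}{j_s!}\le F(\br_\bj)\exp(n^{0.245}).
\]
The far terms therefore total at most
\[
 e^{-D/(2a^2)}\sum_{\pi,M_0}2^{-|E(\sigma)|}F(\br_\bj)\,\Pr(\cU,\ M\text{ and }M_0\text{ are independent}).
\]
On $\cU$ we have $N_{\bt-\bj}F(\br_\bj)\le W_k\le eV$ for each of the at most $n^2$ profiles $\bj$. With \eqref{eq:onU}, this bounds the last display by $e^{-D/(2a^2)}n^2(eV)^2$. Thus \eqref{eq:second} becomes
\[
 e^{-4L^3}V^2\le Ve^{O(n^{0.2})}+e^{-D/(2a^2)}n^2(eV)^2,
\]
which is false since $V\ge e^D$. \qed

\subsection{Proof of Lemma~\ref{lem:first}}\label{ss:first}

We shall show that $G$ has nearly the expected number of packings with large parts, and then appeal to Corollary~\ref{cor:structure}. We first record some estimates, which will be used again in \S\ref{s:peak}.

Let $\bt$ be supported on $\{a,A\}$, with $t_s\le\mu_s$ and $(1-\|\bt\|/n)^{-A}\le n^{0.242}$. Fix a packing $M$ with profile $\bt$, and let $G'=G-E(M)$. By \eqref{eq:bias}, for any $\eta>0$,
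\begin{equation}\label{eq:many}
 \Pr(N_\bt(G')\le\eta\,\E N_\bt)\le\eta .
\end{equation}
Call a set of size $s\in\{a,A\}$ \emph{special} if it contains a pair from $E(M)$ but is not a part of $M$. Then
\begin{equation}\label{eq:special}
 \E[\text{number of special independent $s$-sets in }G']\le n^{o(1)}(\mu_s/n+1).
\end{equation}
Indeed, Lemma~\ref{lem:weights}(iii) covers all except those with $a$ vertices in one part. These contribute at most $At_A$ if $s=a$, and at most $|\bt|An2^{-a}$ if $s=A$.

Consider the independent packings $M'$ of $G'$ with profile $\bt$ in which the parts shared with $M$ have profile $\bl$ and the special parts have profile $\bj$. Their other parts are independent in $G$. Choose the shared parts, then the special parts, and then the others. By \eqref{eq:F} and \eqref{eq:special}, the expected number of such $M'$ is at most
\begin{equation}\label{eq:types}
 \E N_\bt\cdot T_{\bl}\prod_s\frac{n^{j_s/4}}{j_s!},\qquad\text{where}\quad
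 T_{\bl}=\frac{\prod_s\binom{t_s}{\ell_s}^2}{\E N_{\bl}}\le\prod_s\frac1{\ell_s!}\Bigl(\frac{t_s^2}{\mu_s(n-\|\bl\|)}\Bigr)^{\ell_s}.
\end{equation}
Here each special part has contributed a factor $n^{o(1)}(\mu_s/n+1)t_s/\mu_s(n-\|\bt\|)\le n^{1/4}$.

When only size $a$ occurs we write $N_t$, $R_t$ and $T_\ell$, and put $m_i=\mu_a(n-ai)$. Thus $t!\,\E N_t=\prod_{i<t}m_i$, and $\log m_i$ is decreasing and concave in $i$. Compare $(\log m_i)_{i<t}$ with the arithmetic progression having the same first term and the same sum. By concavity, the progression has smaller partial sums and a larger last term. Using $\log\ell!\le\frac\ell t\log t!$ and $t!\le t^t$, we obtain
\begin{gather}
 \log\E N_\ell\ge\frac{\ell(t-\ell)}{t-1}\log\frac{\mu_a}t+\frac{\ell(\ell-1)}{t(t-1)}\log\E N_t,\notag\\
 m_{t-1}\le(\E N_t)^{2/t}\,t^2/\mu_a .\label{eq:last}
\end{gather}
With $q=\min(\ell,t-\ell)$, the first inequality gives
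\begin{equation}\label{eq:T}
 \log T_\ell\le2q\log\frac{et}q-\frac q2\log\frac{\mu_a}t-\frac{\ell(\ell-1)}{t(t-1)}\log\E N_t .
\end{equation}
Also, suppose that $\E N_{t+\Delta}\ge e^{-L^3}$, where $\sqrt n\le\Delta\le t$. As $m_i$ is decreasing, Stirling's formula gives
\begin{equation}\label{eq:shrink}
 \log\E N_t\ge-L^3+\frac t{t+\Delta}\log(t+\Delta)!-\log t!\ge\Delta/3 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Regularising does not decrease $F$ or increase $Q$, so let $\bk=\bt^0+\br$ be regular. Fix a small $\eps>0$, and in this proof let $D=\lceil n^\eps Q(\bk)\rceil$. Define $t_s=0$ if $t^0_s\le2D$, and $t_s=t^0_s-D$ otherwise. By the definition of $Q$,
\begin{equation}\label{eq:ts}
 t_s\le n^{-\eps}\mu_s\qquad\text{and}\qquad t_s^2/\mu_s\le n^{-\eps}D .
\end{equation}
We claim that whp only $o(\E N_\bt)$ of the packings $M'$ above have $|\bl+\bj|\ge D$.

\emph{Case 1: $\ell_a\le n/L^2$.} Here $\|\bl\|=O(n/L)$, so $\mu_s(n-\|\bl\|)=\Theta(\mu_s)$. Multiply \eqref{eq:types} by $e^{|\bl+\bj|-D}\ge1$ and sum. By \eqref{eq:ts}, the expected number is at most $\E N_\bt\exp(O(n^{-\eps}D)-D)$.

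\emph{Case 2: $\ell_a>n/L^2$ and $\xi>1/2$.} We have $t_a^2/\ell_a=O(n)$ and $\mu_a(n-\|\bl\|)\ge n^{1.25}$, while $t_A\le n^{0.8}$. So $T_{\bl}\le e^{-\ell_a}$, and the sum of \eqref{eq:types} is $o(\E N_\bt)$.

\emph{Case 3: $\ell_a>n/L^2$ and $\xi\le1/2$.} Now $t_A=0$, since $\mu_A<D$. Write $t=t_a$, $\ell=\ell_a$ and $h=t-\ell$. By \eqref{eq:shrink}, $\log\E N_t\ge D/3$. If $h\ge tn^{-\eps/5}$, then \eqref{eq:T} and \eqref{eq:ts} give $T_\ell\le e^{-q}\le e^{-\sqrt n}$. If $h<tn^{-\eps/5}$ and $\log\E N_t\ge t$, then \eqref{eq:T} gives $T_\ell\le e^{-t/2}$. These terms are negligible.

There remain the packings with $h<tn^{-\eps/5}$, when $\log\E N_t<t$. In this situation \eqref{eq:last} and \eqref{eq:ts} give $m_{t-1}\le e^2n^{-\eps}D$. Put $D_1=n^{-\eps/2}D$. The number of all packings with $h<2D_1$ is at most $e^{O(D_1L^2)}=o(\E N_t)$. We show that whp none with $2D_1\le h<tn^{-\eps/5}$ is independent in $G'$.

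By \eqref{eq:special}, whp $G'$ has at most $D_1$ special independent $a$-sets. Such an $M'$ would then contain $g=\lceil h/2\rceil$ disjoint sets that are independent in $G$ and together meet only $i\le2g$ parts of $M$. Given these $i$ parts, the sets lie among $n-a(t-i)\ge n/2$ vertices. A random set of $ag$ of these vertices meets all $i$ parts with probability at most $(2a^2g/n)^i$. Also $m_{t-i}\le2m_{t-1}$, since $ia^2=o(n)$. So the expected number of such families is at most
\[
 \sum_{i\le2g}\binom ti\Bigl(\frac{2a^2g}n\Bigr)^i\frac{(2m_{t-1})^g}{g!}
 \le\frac{(2m_{t-1})^g}{g!}\sum_{i\le2g}\frac{(2ag)^i}{i!}
 \le\Bigl(\frac{2e^3a^2m_{t-1}}g\Bigr)^g\le2^{-g}.
\]
Summing over $g\ge D_1$ completes the proof of the claim.

By the claim and \eqref{eq:many}, with probability at least $1/2$ there are at least $\E N_\bt/5$ packings $M'$ with $|\bl+\bj|<D$. Deleting the shared and special parts from one of them leaves an independent packing of $G$, and each packing arises in this way at most $e^{O(DL^2)}$ times. Moreover $\E N_\bt\ge e^{-O(DL)}\E N_{\bt^0}$ by \eqref{eq:F}. So some $\bt'\le\bt^0$ with $|\bt^0-\bt'|\le5D$ has $N_{\bt'}\ge e^{-O(DL^2)}\E N_{\bt^0}$. By \eqref{eq:convert},
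\[
 W_{|\bk|}\ge N_{\bt'}F(\br_{\bt^0-\bt'})\ge e^{-O(DL^2)}F(\bk).
\]
But whp $\log W_{|\bk|}=O(\sqrt nL^3)$, by Corollary~\ref{cor:structure}. Hence $\log F(\bk)\le O(DL^2)$. As $\eps$ was arbitrary, the lemma follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:peak} and~\ref{thm:clt}}\label{s:peak}

If $\xi>0.01$, then Theorem~\ref{thm:zigzag} and \eqref{eq:lambda} give $\Var\chi^*\le n^{0.99+o(1)}=o(w_n^2)$. In the second part of Theorem~\ref{thm:peak}, and in Theorem~\ref{thm:clt}, we have $a=\alpha$ and $\xi<0$. So throughout this section we assume that $\xi\le0.01$. We keep the notation $N_t$, $R_t$, $m_t$ of \S\ref{ss:first}, and write
\[
 k=\bar k,\qquad \mu=\mu_a=xn/L^2 .
\]

\subsection{Preliminaries}

Let $t^*$ be the largest $t$ with $\E N_t\ge e^{-L^3}$. From $\log\E N_t\le t\log(e\mu/t)-a^2t(t-1)/(2n)$ we get
\begin{equation}\label{eq:tstar}
 t^*\le k/100,\qquad t^*=O\bigl(n\log(2+x)/L^2\bigr),\qquad\log(\mu/m_{t^*})=O(\log(2+x)).
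\end{equation}
For $t\le t^*$, let $z_t$ be the maximum of $F(\br)$ over complete profiles with $k$ parts and large part $t\be_a$. By the last sentence of Lemma~\ref{lem:regular}, we may add or subtract $\bv_a$ in the maximisers. So \eqref{eq:move} gives $z_{t+1}/z_t=\Theta(k/m_t)$ for $t<t^*$. For $t\ge t^*$ define $z_{t+1}=z_tk/m_{t^*}$. Then for all $t$,
\begin{equation}\label{eq:fug}
 \log(z_{t+1}/z_t)=\log(L/x)+O(\log(2+x)).
\end{equation}

Let $Z=\sum_tN_tz_t$, and note that $|\log Z|\le n^2$ always. On $\cG$ only $t\le t^*$ contribute, so $Z\le nW_k$. Conversely, the profile in \eqref{eq:regmax} has $k_A\le n^{0.02}$ by \eqref{eq:feas}, and $N_\bt\le n^{Ak_A}N_{k_a}$. So \eqref{eq:convert} gives $W_k\le Z\exp(n^{0.1})$. By Corollary~\ref{cor:structure}, with probability $1-e^{-\Omega(L^2)}$,
\begin{equation}\label{eq:Z}
 \log Z=(c_0+o(1))L^2(k-\chi^*)+O(n^{1/4}).
\end{equation}

For a pair $b$, let $\Delta_b=\log Z(G-b)-\log Z(G+b)$, and let $n_b$ be the number of independent $a$-sets of $G-b$ containing $b$. A packing uses at most one of these sets. Removing it and applying \eqref{eq:fug}, we get
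\begin{equation}\label{eq:Delta}
 0\le\Delta_b\le\log(1+n_be^\Lambda),\qquad\text{where }\Lambda=C(\log L+|\log x|)
\end{equation}
for a constant $C$. Let $\zeta_b=C'Ln_b1_{\{n_b\ge2\}}$, where $C'$ is a large constant. Then $\Delta_b\le\zeta_b$ when $n_b\ge2$. By \eqref{eq:pairs},
\begin{equation}\label{eq:zeta}
 \sum_b\E[n_b(n_b-1)]\le a^2\Xi_a\le n^{0.03},\qquad\text{so}\qquad\sum_b\E\zeta_b^2\le n^{0.1}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:peak}}

Since $k$ is a median of $\chi^*$, \eqref{eq:Z} and Chebyshev's inequality give $|\E\log Z|=O(\sqrt{\Var\log Z}+n^{1/4})$. Using \eqref{eq:Z} again, $\Var\chi^*=O(L^{-4}\Var\log Z+\sqrt n)$. So for the upper bound it suffices to show that
\begin{equation}\label{eq:goal}
 \Var\log Z=O(n\log^2L/L^2).
\end{equation}
Given $G$, choose an independent packing $M$ of $a$-sets with probability $z_{|M|}/Z$. For a non-edge $b$ we have $\Pr(b\in E(M)\mid G)=1-e^{-\Delta_b}\ge\Delta_b/(1+\Delta_b)$. By \eqref{eq:Delta}, $\Delta_b\le(\Lambda+2)\Pr(b\in E(M)\mid G)+\zeta_b$. Lemma~\ref{lem:entropy} and \eqref{eq:zeta} now give
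\begin{equation}\label{eq:varZ}
 \Var\log Z\le4(\Lambda+2)^2\,\E\log(1/R_{|M|})+O(n^{0.1}).
\end{equation}
Whenever $N_t\ge1$, we have $\log(1/R_t)\le\log\E N_t\le\min(\mu,nL)$. This proves \eqref{eq:goal} when $x$ is at most any given constant $x_0$.

Suppose that $x\ge x_0$, with $x_0$ large. Then $t^*\ge\lfloor n/L^2\rfloor$, because $m_t=\Omega(\mu)$ for $t\le n/L^2$. Also $\mu/t^*\ge x^{0.9}$ by \eqref{eq:tstar}. Let $\Delta=\lceil t^*x^{-1/10}\rceil$ and $t=t^*-\Delta$, so that $\log\E N_t\ge\Delta/3$ by \eqref{eq:shrink}. We apply \eqref{eq:T} with $\ell\ge\Delta$. If $t-\ell\ge tx^{-1/5}$, then
\[
 \log T_\ell\le q(2+0.4\log x-0.45\log x)\le-q.
\]
Otherwise $\log T_\ell\le O(tx^{-1/5}\log x)-\Delta/4\le-\Delta/5$. In both cases $T_\ell\le e^{-\sqrt n}$.

Now use \eqref{eq:many} with $\eta=1/n$, together with \eqref{eq:special} and \eqref{eq:types}. With probability $1-O(n^{-0.4})$, the graph $G'$ has an independent packing of $t$ sets of size $a$ with fewer than $\Delta$ shared parts and at most $\sqrt n\le\Delta$ special parts. In that case $N_{t'}(G)\ge1$, where $t'=t^*-3\Delta$.

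For $t'\le i\le t^*$ we have $\E N_i/\E N_{i+1}=(i+1)/m_i\le x^{O(1)}$ by \eqref{eq:tstar}. As $\E N_{t^*+1}<1$, it follows that $\log\E N_i\le O(\Delta\log x)$. For $i<t'$, on $\cG\cap\{N_{t'}\ge1\}$ we have $1/R_i\le e^{L^3}/R_{t'}\le e^{L^3}\E N_{t'}$. Therefore
\[
 \E\log(1/R_{|M|})\le O(\Delta\log x+n^{0.6}L)=O\bigl(nx^{-1/10}\log^2x/L^2\bigr).
\]
Substituting into \eqref{eq:varZ} proves \eqref{eq:goal}.

For the lower bound, suppose that $x=\Theta(1)$ and that $I_n$ has length $o(w_n)$. By the upper bound, we may assume that $I_n$ lies within $O(w_n)$ of $k$. Note that $w_nL^2=\Theta(\sqrt\mu\log L)$. By \eqref{eq:Z}, outside an event of probability $o(1)$, the event $\chi^*\in I_n$ then forces $\log Z$ into a fixed interval $[y',y]$ of length $o(\sqrt\mu\log L)$.

Choose $r\to\infty$ with $r=o(\sqrt\mu)$ and $y-y'=o(r\log L)$, and form $G^+$ as in Lemma~\ref{lem:coupling}, with $s=a$. Whp the independent $a$-sets of $G$ cover $O(n/L)$ vertices. Given the earlier sets, each $S_i$ avoids these vertices with probability $\Omega(1)$, so whp $\Omega(r)$ of the $S_i$ do. These sets can be added to every packing counted by $Z(G)$. By \eqref{eq:fug}, $\log Z(G^+)\ge\log Z(G)+\Omega(r\log L)$. Lemma~\ref{lem:coupling} now gives $\Pr(\log Z\in[y',y])=o(1)$. \qed

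\subsection{Proof of Theorem~\ref{thm:clt}}

Here $x\to0$. Let $\Lambda_0=\log(L/x)$, so that $g(n)=\Lambda_0\sqrt\mu/(c_0L^2)$, and let $f=\log Z-\Lambda_0X_a$. As in Yan's treatment of very dense graphs~\cite{Yan}, we bound the variance of this difference and not its size. We claim that
\begin{equation}\label{eq:varf}
 \Var f=o(\Lambda_0^2\mu).
\end{equation}

For an $a$-set $S$, let $U_S=\Lambda_0$ if, after deleting the edges inside $S$, some other independent $a$-set meets $S$. Otherwise let $U_S=1$. The first case has probability $O(\mu a^2/n+\Xi_a/\mu)=o(1)$, so $\E U_S^2=o(\Lambda_0^2)$. For a pair $b\subset S$, let $I_{S,b}$ indicate that $S$ is independent in $G-b$.

If $n_b=1$, and the set concerned meets no other independent $a$-set of $G-b$, then it can be added to every packing counted by $Z(G+b)$. In this case $\Delta_b=\Lambda_0+O(1)$ by \eqref{eq:fug}. Using \eqref{eq:Delta} in the other cases, we obtain
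\[
 |f(G+b)-f(G-b)|=O\Bigl(\zeta_b+\sum_{S\supset b}I_{S,b}U_S\Bigr).
\]
Expose the pairs in order, as in Lemma~\ref{lem:entropy}. With \eqref{eq:zeta}, this gives
\[
 \Var f=O\Bigl(n^{0.1}+\sum_i\E\Bigl[\Bigl(\sum_{S\supset b_i}\E[I_{S,b_i}U_S\mid\cF_{i-1}]\Bigr)^2\Bigr]\Bigr).
\]
Expand the square. By Harris's inequality, the term for $S\ne S'$ is at most $\Lambda_0^2\E[I_{S,b_i}I_{S',b_i}]$, and by \eqref{eq:zeta} these terms total at most $n^{0.1}$. The variables $I_{S,b_i}$ and $U_S$ depend on disjoint sets of pairs. So the term for $S=S'$ is at most $2^{1-\binom a2-h}\,\E U_S^2$, where $h$ is the number of pairs of $S$ exposed after $b_i$. These terms total at most $4\mu\,\E U_S^2$. This proves \eqref{eq:varf}.

Let $Y=(X_a-\mu)/\sqrt\mu$. By \eqref{eq:pairs}, $\E Y^2\to1$. The indicators counted by $X_a$ are decreasing functions of the edges, so the Stein--Chen bound~\cite[Chapter~2]{BHJ} shows that $X_a$ is within total variation distance $\Var X_a/\mu-1+2^{1-\binom a2}=o(1)$ of a Poisson variable with mean $\mu$. Hence $Y$ converges in distribution to $N(0,1)$.

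By \eqref{eq:varf}, there are constants $\beta_n$ such that $\log Z/(\Lambda_0\sqrt\mu)-Y-\beta_n\to0$ in mean square. Since $k$ is a median of $\chi^*$ and $\sqrt\mu\ge n^{2/5}$, \eqref{eq:Z} forces $\beta_n\to0$. Applying \eqref{eq:Z} once more, $(\chi^*-k)/g(n)+Y\to0$ in mean square. In particular $\E\chi^*=k+o(g(n))$, and all the assertions of the theorem follow. \qed

\end{document}
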